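\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\wt}{\widetilde}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\define}[1]{\textbf{#1}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\med}{med}

\begin{document}
\title[Rank and translation distance]{A linear threshold for the rank of a fibered hyperbolic $3$--manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the fundamental group of a genus $g$ surface bundle over the circle has rank $2g+1$ once the monodromy has curve graph translation distance at least $Cg$, for a universal constant $C$. Examples show that the linear order of this threshold is optimal.
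\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $S$ be a closed orientable surface of genus $g\ge 2$, and let $M_\phi$ be the mapping torus of an orientation-preserving pseudo-Anosov map $\phi\colon S\to S$. Generators of $\pi_1(S)$, together with one loop around the circle, generate $\pi_1(M_\phi)$. Its \emph{rank}, the least size of a generating set, is therefore at most $2g+1$. It can be far smaller, since one manifold may fiber with infinitely many genera.

One expects the obvious generating set to be minimal when $\phi$ is complicated. A natural measure of this is the \emph{translation distance}
\[
\tau(\phi)=\min_\alpha d_S(\alpha,\phi(\alpha))
\]
in the curve graph of $S$. Bachman and Schleimer \cite{BaS} proved the corresponding statement for Heegaard genus as soon as $\tau(\phi)$ exceeds a linear function of $g$. Rank is harder to control, because a generating set does not come with an embedded surface. Biringer and Souto \cite{BiS} proved that the rank is $2g+1$ when $\tau(\phi)$ exceeds some threshold depending on $g$. This leaves the problem of determining how the threshold grows with the genus. We show that it grows linearly.

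\subsection*{Main results}
A constant is \emph{universal} if it depends on nothing; in particular it is independent of $g$.

\begin{theorem}[Rank from translation distance]\label{th:rank}
There is a universal constant $C$ such that
\[
\rank\pi_1(M_\phi)\ \ge\ \min\{\,2g+1,\ \tau(\phi)/C\,\}.
\]
If $\tau(\phi)\ge C(2g+1)$, then the rank is $2g+1$ and all generating tuples of this size are Nielsen equivalent.
\end{theorem}

Gadre and Tsai \cite{GT} show that $\tau(\phi^n)\ge cn/g^2$ for a universal $c>0$. So the second conclusion holds for the $n$th power of \emph{every} pseudo-Anosov map once $n$ exceeds a universal multiple of $g^3$.

Our second result shows that no sublinear threshold will do.

\begin{theorem}[Sharpness]\label{th:sharp}
For every $g\ge3$ and every odd $n\ge1$ there is a pseudo-Anosov map $\phi$ in genus $g$ with $\tau(\phi)=n$ and $\rank\pi_1(M_\phi)\le g+2n+1$. In particular, there are examples with $\tau(\phi)\ge g/2-2$ and rank at most $2g$.
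\end{theorem}

We deduce Theorem~\ref{th:rank} from a statement about all subgroups with few generators.

\begin{theorem}[Subgroup dichotomy]\label{th:dichotomy}
There is a universal constant $C'$ with the following property. Let $F$ be a free group of rank $r\ge1$, let $\theta\colon F\to\pi_1(M_\phi)$ be a homomorphism, and suppose that
\[
\tau(\phi)\ \ge\ C'\,r\cdot\max\{1,\log_g r\}.
\]
Then either
\begin{itemize}
\item $\theta(F)$ is free, or
\item $\theta$ maps a free factor of $F$ onto a finite-index subgroup of $\pi_1(S)$.
\end{itemize}
\end{theorem}

\subsection*{Relation to previous work}
Souto \cite{So} obtained the conclusions on rank and Nielsen equivalence for all large powers of a fixed pseudo-Anosov map. Biringer \cite{Bi} determined the rank for all but finitely many bundles with a given genus and a given lower bound on injectivity radius. The theorem of Biringer and Souto \cite{BiS} needs no such bound, and is the closest antecedent of Theorem~\ref{th:rank}. These arguments use the hyperbolic metric, with constants that depend on the genus. We are not aware of an earlier estimate for the threshold.

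Like those authors we represent a generating set by a graph of least length, an idea of White \cite{Wh}. Our use of it is close to the Nielsen methods of Arzhantseva--Ol'shanskii \cite{AO} and Kapovich--Weidmann \cite{KW}. However, we measure length in a discrete variant of the singular solv metric of Cannon and Thurston \cite{CT}. Uniformity in the genus comes from the theorem of Aougab \cite{Ao} and Bowditch \cite{Bo} that curves with polynomially many intersections are a bounded distance apart. Minsky and Taylor \cite{MT} combined that theorem with flat geometry to bound projections to immersed subsurfaces.

\subsection*{Summary of paper}
Section~\ref{sec:background} collects background. In Section~\ref{sec:model} we build a uniformly hyperbolic graph $\G$ on which $\pi_1(M_\phi)$ acts. It is divided into levels, and the monodromy shifts these by an amount proportional to $\tau(\phi)$.

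Section~\ref{sec:levels} contains the main estimate, Proposition~\ref{prop:few}. It says that the triangles spanned by an orbit of an infinite-index subgroup of $\pi_1(S)$ have their centers on a number of levels that is linear in the rank.

In Section~\ref{sec:dichotomy} we cut a shortest graph at two levels, each far from the centers produced by cutting at the other. The pieces generate their free product, and Theorems~\ref{th:rank} and~\ref{th:dichotomy} follow. The examples are constructed in Section~\ref{sec:sharp}, which is independent of the rest.

\section{Background}\label{sec:background}

Throughout, $\pi=\pi_1(S)$ and $\Gamma=\pi_1(M_\phi)$.

\subsection{Short curves and the curve graph}
Bowditch \cite{Bo} proves that if $2^n\, i(\alpha,\beta)\le(2g-4)^{n+1}$, then $d_S(\alpha,\beta)\le2(n+1)$. For small $g$ we use instead the inequality $d_S(\alpha,\beta)\le 2\log_2 i(\alpha,\beta)+2$ for intersecting curves \cite{He}. Together they give a universal $C_0$ such that, for all $I\ge g$,
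\begin{equation}\label{eq:int}
i(\alpha,\beta)\le I\quad\Longrightarrow\quad d_S(\alpha,\beta)\le C_0\log_g I .
\end{equation}

\begin{lemma}\label{lem:short}
Give $S$ the flat metric of a unit-area quadratic differential. Some essential simple closed curve has length at most $2$. For $B\ge g$, those of length at most $B$ form a set of diameter at most $C_1\log_gB$ in the curve graph, where $C_1$ is universal.
\end{lemma}

\begin{proof}
A shortest essential loop $\alpha$ is simple. Its length $|\alpha|$ is at most $2$, as otherwise a disk of radius $1$, and area greater than $1$, would embed. Let $\beta$ be a geodesic of length at most $B$ in a simple class, and put $\epsilon=1/(20g)$. By \eqref{eq:int}, it suffices to find a curve equal to or disjoint from $\alpha$ whose intersection number with $\beta$ is at most $200gB$.

Suppose $|\alpha|\ge\epsilon$. Cut $\alpha$ into three equal arcs, and $\beta$ into at most $3B/\epsilon+1$ arcs of length at most $\epsilon/3$. In the universal cover, a lift of an arc of $\beta$ meets at most one lift of each arc of $\alpha$. Thus $i(\alpha,\beta)\le 9B/\epsilon+3\le200gB$.

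Suppose $|\alpha|<\epsilon$. We may take $\alpha$ to pass through a singularity. For $\rho\in[\epsilon/2,\epsilon]$ it lies in the interior of the $\rho$--neighborhood $U_\rho$ of the singular set. The cone angles sum to less than $12\pi g$, so $U_\rho$ has area less than $1/3$ and boundary length less than $2$. By the coarea inequality we can choose a generic $\rho$ for which $\beta$ meets $\partial U_\rho$ at most $2B/\epsilon=40gB$ times.

It remains to see that some component of $\partial U_\rho$ is essential. If not, the components bound disks, of total area less than $1/3$ by the isoperimetric inequality in nonpositive curvature. The complement of these disks is connected and too large to lie in $U_\rho$. So $U_\rho$ lies in the disks, which is impossible as it contains $\alpha$.
\end{proof}

\subsection{The two trees}\label{sec:trees}
Let $q$ be the unit-area flat structure of $\phi$, so that $\phi$ multiplies vertical lengths by $\lambda>1$ and horizontal lengths by $\lambda^{-1}$. Let $X$ be its universal cover, a CAT$(0)$ plane. The group $\Gamma$ acts on $X$ by the lifts of the powers of $\phi$.

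Collapsing the vertical leaves of $X$ gives an $\R$--tree $T^h$, whose metric $d_h$ measures horizontal displacement. Collapsing the horizontal leaves gives $(T^v,d_v)$. We write $x^h,x^v$ for the images of $x\in X$, and regard $d_h,d_v$ also as pseudometrics on $X$. The following facts are standard (compare \cite{Gu}).
\begin{itemize}
\item The map $x\mapsto(x^h,x^v)$ embeds $X$ in $T^h\times T^v$. Each vertical leaf, singular or not, embeds isometrically in $T^v$, and each horizontal leaf in $T^h$.
\item Flat geodesics project monotonically to geodesics in both trees. In particular, the translation lengths $\|\gamma\|_h,\|\gamma\|_v$ of $\gamma\in\pi$ are the horizontal and vertical lengths of its closed geodesic.
\end{itemize}

For $x,y,z\in X$, the coordinatewise median $\med(x,y,z)$ lies in $X$. Indeed, the vertical leaf given by the median in $T^h$ meets all three sides of the flat triangle. Its image in $T^v$ is then a subtree meeting all three sides of the tripod, so it contains the median there. We write
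\[
I(x,y)=X\cap\big([x^h,y^h]\times[x^v,y^v]\big).
\]
A \define{rectangle} is a product of two segments that is contained in $X$. Because leaves map to subtrees, a product of segments is a rectangle whenever its four corners lie in $X$. The interior of a nondegenerate rectangle is Euclidean.

\subsection{Hyperbolic graphs}\label{sec:hyp}
We use the following criterion \cite[Proposition 3.1]{Bo}.

\begin{lemma}[Bowditch]\label{lem:criterion}
Suppose that each pair of vertices $\xi,\eta$ of a connected graph lies in a connected subgraph $\PP(\xi,\eta)$. Suppose that $\PP(\xi,\eta)$ has diameter at most $k$ when $d(\xi,\eta)\le1$, and always lies in the $k$--neighborhood of $\PP(\xi,\zeta)\cup\PP(\zeta,\eta)$. Then the graph is hyperbolic, and $\PP(\xi,\eta)$ is at bounded Hausdorff distance from every geodesic $[\xi,\eta]$. The constants depend only on $k$.
\end{lemma}

We write $(\xi\cdot\eta)_o$ for the Gromov product, and $\delta$--hyperbolic means that $(\xi\cdot\eta)_o\ge\min\{(\xi\cdot\zeta)_o,(\zeta\cdot\eta)_o\}-\delta$. The \define{foot} of $\zeta$ on a geodesic $[\xi,\eta]$ is its point at distance $(\eta\cdot\zeta)_\xi$ from $\xi$. If $o\in[\xi,\eta]$ and the foot of $\zeta$ lies between $\xi$ and $o$, at distance $s$ from $o$, the triangle inequality gives
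\begin{equation}\label{eq:foot}
(\zeta\cdot\xi)_o\ge s.
\end{equation}

\section{A uniformly hyperbolic model}\label{sec:model}

In this section we turn translation distance into a sequence of well-separated scales on $X$, and assemble them into a graph.

\subsection{Scales}

\begin{proposition}[Scales]\label{prop:scales}
There is a universal $C_2$ such that if $P\ge\max\{g,100\}$ and $N\ge 1$ is an integer with $\tau(\phi)\ge C_2N\log_gP$, then there are positive numbers $h_j,v_j$, for $j\in\Z$, satisfying:
\begin{enumerate}
\item[(S1)] $h_{j+N}=\lambda^{-1}h_j$ and $v_{j+N}=\lambda v_j$;
\item[(S2)] $h_j\ge Ph_{j+1}$ and $v_{j+1}\ge Pv_j$;
\item[(S3)] no nontrivial $\gamma\in\pi$ has both $\|\gamma\|_h\le h_{j+1}$ and $\|\gamma\|_v\le v_j$;
\item[(S4)] no rectangle has both width at least $h_j/2$ and height at least $v_{j+1}/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $q_t$ be obtained from $q$ by scaling horizontal lengths by $e^t$ and vertical lengths by $e^{-t}$. Choose simple curves $\alpha_t$ of $q_t$--length at most $2$, with $\alpha_{t+\log\lambda}=\phi(\alpha_t)$. Put $D=C_1\log_g(2P)$, and choose $C_2$ so that $\tau(\phi)\ge3DN$. By Lemma~\ref{lem:short}, $d_S(\alpha_s,\alpha_t)\le D$ when $|s-t|\le\log P$.

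Subdivide $[0,\log\lambda]$ into steps of length at most $\log P$. For $0\le j<N$, let $t_j$ be the first subdivision point with $d_S(\alpha_0,\alpha_{t_j})\ge 4Dj$, after enlarging $C_2$ so that $\tau(\phi)\ge4DN$. This distance is then at most $4Dj+D$. Extend by $t_{j+N}=t_j+\log\lambda$. For every $j$ we have $d_S(\alpha_{t_j},\alpha_{t_{j+1}})\ge3D$. Hence $t_{j+1}-t_j>\log P$, and
\begin{equation}\label{eq:nocommon}
\text{no essential closed curve has length at most $2P$ in both $q_{t_j}$ and $q_{t_{j+1}}$.}
\end{equation}
For a simple curve this follows from Lemma~\ref{lem:short}, which would put it within $D$ of both $\alpha_{t_j}$ and $\alpha_{t_{j+1}}$. In general, a closed geodesic is geodesic for every $q_t$, and its image contains an essential embedded circle.

Set $h_j=20e^{-t_j}$ and $v_j=20e^{t_j}$. Then (S1) and (S2) hold. An element violating (S3) would have length at most $40$ at both times, contrary to \eqref{eq:nocommon}.

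Suppose that a rectangle $R$ violates (S4). Its sides have length at least $10$ in both $q_{t_j}$ and $q_{t_{j+1}}$. The central $q_{t_j}$--square of side $1.1$ has area greater than $1$, so some $\gamma\ne1$ in $\pi$ takes a point $x$ of this square to another. The derivative of $\gamma$ there is $\pm1$. It is not $-1$, since $\gamma$ would then fix the midpoint of $[x,\gamma x]$. So $\gamma$ agrees with a translation at all interior points of $R$ whose translates are interior to $R$. The components of this translation are at most $0.11$ times the sides of $R$.

The same argument in $q_{t_{j+1}}$ gives an element $\gamma'$. Now $\gamma\gamma'$ and $\gamma'\gamma$ agree at the center of $R$, so $\gamma$ and $\gamma'$ commute and are powers of one element. That element has length at most $2$ at both times, contradicting \eqref{eq:nocommon}.
\end{proof}

\subsection{The graph}
Fix such scales. Write $x\sim_jy$ if $d_h(x,y)\le h_j$ and $d_v(x,y)\le v_j$. Let $\G$ be the graph with vertex set $X\times\Z$ in which $(x,j)$ is joined to $(x,j+1)$, and to $(y,j)$ whenever $x\sim_jy$. We call $j$ the \define{level} of $(x,j)$, and extend the level to a $1$--Lipschitz function on $\G$. By (S1), $\Gamma$ acts on $\G$, with a lift of $\phi^n$ raising levels by $nN$.

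\begin{lemma}\label{lem:acyl}
If $\gamma\in\pi$ moves each of two vertices of $\G$ by at most an integer $R\ge 1$, and their levels differ by more than $4R$, then $\gamma=1$.
\end{lemma}

\begin{proof}
Let the levels be $i<k$. A path of length $R$ starting at level $i$ has vertical displacement at most $Rv_{i+R}\le v_{i+2R}$. So $\|\gamma\|_v\le v_{i+2R}$, and likewise $\|\gamma\|_h\le h_{k-2R}$. Apply (S3).
\end{proof}

Next we define the level at which a vertex $\xi=(x,k)$ is seen from a point $w\in X$. We say that $\xi$ is \define{above} $(w,j)$ if there is $u\in I(w,x)$ such that
\[
d_h(w,u)\le h_j,\quad\text{and either }\ d_v(w,u)\ge v_j\ \text{ or }\ (u=x\text{ and }k\ge j).
\]
We say that $\xi$ is \define{below} $(w,j)$ if there is $u\in I(w,x)$ such that
\[
d_v(w,u)\le v_j,\quad\text{and either }\ d_h(w,u)\ge h_j\ \text{ or }\ (u=x\text{ and }k\le j).
\]
We call $u$ a \emph{witness}. Being above $(w,j)$ holds for all very negative $j$ and persists as $j$ decreases. Being below holds for all large $j$ and persists as $j$ increases.

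A vertex $\xi$ cannot be both above $(w,j+1)$ and below $(w,j)$. Suppose $u,u'$ were witnesses. If either uses the second alternative, the inequalities conflict directly. Otherwise $u$, $u'$, $\med(w,u,u')$ and $\med(x,u,u')$ are the corners of a rectangle of width at least $h_j-h_{j+1}$ and height at least $v_{j+1}-v_j$, contrary to (S4). We may therefore define
\[
\ell_w(\xi)=\max\{\,j:\xi\text{ is above }(w,j)\,\},
\]
and if $\xi$ is below $(w,j)$ then $\ell_w(\xi)\le j$. Note that $\ell_w(x,k)=k$ whenever $w\sim_kx$.

\begin{lemma}\label{lem:ell}
Let $\xi=(x,k)$ and $\eta=(y,l)$.
\begin{enumerate}
\item Suppose $w\sim_iw'$. If $\ell_w(\xi)\ge i+1$ then $\ell_{w'}(\xi)\ge i-1$. If $\ell_w(\xi)\le i-2$ then $\ell_{w'}(\xi)\le i$.
\item If $m\in I(w,x)\cap I(w,y)$ and $\ell_w(\xi)<i<\ell_w(\eta)$, then $w\sim_im$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $u$ witness that $\xi$ is above $(w,i+1)$, and put $u'=\med(w',u,x)$. Then $d_h(w',u')\le d_h(w',u)\le h_i+h_{i+1}\le h_{i-1}$. Since $u=\med(w,u,x)$, we have $d_v(u,u')\le v_i$. So either $d_v(w',u')\ge v_{i+1}-2v_i\ge v_{i-1}$, or $u'=u=x$ and $k\ge i+1$. Thus $\xi$ is above $(w',i-1)$. The second assertion follows by exchanging $w$ and $w'$.

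(2) Otherwise the flat geodesic $[w,m]$ has a point $u\sim_iw$ with $d_v(w,u)=v_i$ or $d_h(w,u)=h_i$. In the first case $\xi$ is above $(w,i)$, and in the second $\eta$ is below it.
\end{proof}

\subsection{Hyperbolicity and centers}
Given three vertices $\xi,\eta,\zeta$, let $m$ be the median of their positions in $X$, and let $i$ be the middle one of $\ell_m(\xi),\ell_m(\eta),\ell_m(\zeta)$. We call $(m,i)$ their \define{center}. The vertices need not be distinct, and the center of $\xi,\xi,\xi$ is $\xi$.

\begin{proposition}[Uniform hyperbolicity]\label{prop:hyp}
There is a universal integer $\kappa\ge1$ such that $\G$ is $\kappa$--hyperbolic and, for every geodesic $[\xi,\eta]$:
\begin{enumerate}
\item the foot of $\zeta$ on $[\xi,\eta]$ is within $\kappa$ of the center of $\xi,\eta,\zeta$;
\item a vertex of $[\xi,\eta]$ lying between the feet of $\xi'$ and $\eta'$, at distance at least $\kappa$ from both, is within $\kappa$ of a vertex of any geodesic $[\xi',\eta']$.
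\end{enumerate}
\end{proposition}

\begin{proof}
Let $x,y,z$ be the positions of $\xi,\eta,\zeta$. Define
\[
\PP(\xi,\eta)=\{(w,i):w\in I(x,y)\text{ and $i$ lies weakly between $\ell_w(\xi)$ and $\ell_w(\eta)$}\}.
\]
This set contains $\xi$ and $\eta$. By Lemma~\ref{lem:ell}(1), if $w'$ is close enough to $w$ then $(w',\ell_{w'}(\xi))$ is within $3$ of $(w,\ell_w(\xi))$. As $I(x,y)$ is connected, the $2$--neighborhood of $\PP(\xi,\eta)$ is connected. If $\xi$ and $\eta$ are equal or adjacent, then $\ell_w(\xi)$ and $\ell_w(\eta)$ are their levels for all $w\in I(x,y)$, and $\PP(\xi,\eta)$ has diameter at most $1$.

We show that each $(w,i)\in\PP(\xi,\eta)$ is within $9$ of $\PP(\xi,\zeta)\cup\PP(\zeta,\eta)$. Let $m=\med(x,y,z)$.

\smallskip
\noindent\textbf{Case 1:} $w\in I(x,m)\cup I(m,y)$. By symmetry assume $w\in I(x,m)$. Then $w\in I(x,z)$ and $m\in I(w,y)\cap I(w,z)$. If $i$ lies between $\ell_w(\xi)$ and $\ell_w(\zeta)$, then $(w,i)\in\PP(\xi,\zeta)$. Otherwise $i$ lies between $\ell_w(\eta)$ and $\ell_w(\zeta)$. If these differ by at most $3$, then $(w,i)$ is within $3$ of $\PP(\xi,\zeta)$.

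If they differ by more, choose $i'$ between them, at least $2$ from each, with $|i-i'|\le2$. By Lemma~\ref{lem:ell}(2), $w\sim_{i'}m$. By Lemma~\ref{lem:ell}(1), one of $\ell_m(\eta),\ell_m(\zeta)$ is at most $i'$ and the other is at least $i'-1$. So $(w,i)$ is within $4$ of $\PP(\zeta,\eta)$.

\smallskip
\noindent\textbf{Case 2:} $w\notin I(x,m)\cup I(m,y)$. Then $w$ and $m$ are opposite corners of a rectangle, whose other corners $\med(x,w,m)$ and $\med(y,w,m)$ fall under Case 1. Let $a$ be its width and $b$ its height. By (S4), either $a<h_i$ or $b<v_{i+1}$.

Suppose $a<h_i$, and let $w'$ be the corner on the horizontal leaf of $w$. Lemma~\ref{lem:ell}(1) at level $i-1$ shows that one of $\ell_{w'}(\xi),\ell_{w'}(\eta)$ is at least $i-2$. Also one of them is at most $i+2$. If $a\le h_{i+2}$, this is the same lemma at level $i+2$. If $a>h_{i+2}$, then $w$, which lies in $I(w',x)$ or $I(w',y)$, witnesses that $\xi$ or $\eta$ is below $(w',i+2)$.

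Suppose $b<v_{i+1}$, and let $w'$ be the corner on the vertical leaf of $w$. The lemma at level $i+2$ shows that one of the two values is at most $i+2$. One of them is at least $i-2$: use the lemma at level $i-1$ if $b\le v_{i-1}$, and otherwise use $w$ as a witness for being above $(w',i-1)$.

In both situations $(w',i')\in\PP(\xi,\eta)$ for some $i'$ with $|i-i'|\le2$. This vertex is within $5$ of $(w,i)$, and Case 1 applies to it.

\smallskip
Lemma~\ref{lem:criterion} now gives uniform hyperbolicity. The center of $\xi,\eta,\zeta$ belongs to all three sets $\PP$, so it is uniformly close to each side of a geodesic triangle. This gives (1). Statement (2) holds in any hyperbolic graph, by approximating a quadrilateral by a tree.
\end{proof}

\section{From subgroups to levels}\label{sec:levels}

The goal of this section is the following estimate.

\begin{proposition}[Few levels]\label{prop:few}
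Let $K<\pi$ be finitely generated and of infinite index. Let $\Xi$ be a nonempty $K$--invariant set of vertices of $\G$, and suppose that
\[
\rank K+|\Xi/K|\le n\le P/100 .
\]
Then the centers of all triples in $\Xi$ lie on at most $100n$ levels.
\end{proposition}

\subsection{Two finite graphs}
Call the images of $\Xi$ in $T^h$ and $T^v$ \emph{marked points}, and let $T^h_\Xi$ and $T^v_\Xi$ be the subtrees they span. Declare the marked points and the branch points of these subtrees to be their vertices.

\begin{lemma}\label{lem:graphs}
The trees $T^h_\Xi$ and $T^v_\Xi$ are simplicial and locally finite. The group $K$ acts freely on each, with at most $3n$ orbits of edges.
\end{lemma}

\begin{proof}
We first show, following Scott and Swarup \cite{SS}, that $\|\cdot\|_h$ is bounded away from zero on $K\ssm\{1\}$. The closed geodesics of $X/K$ lie in a compact set. If their horizontal lengths could tend to zero, a limit would be a complete vertical geodesic in this set. As there are no vertical saddle connections, it would contain a half-leaf.

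The surface $X/K$ is noncompact, and by Scott's theorem \cite{Sc} each of its compact subsets embeds in an intermediate finite cover of $S$. So we would obtain a half-leaf that is not dense in a finite cover. This is impossible, because a power of $\phi$ lifts to a pseudo-Anosov map of that cover.

Hence $K$ acts freely on $T^h$, and its orbits are uniformly discrete. The tree $T^h_\Xi$ is the union of the translates of a finite subtree, only finitely many of which meet a given compact set. So the quotient is a finite graph, with fundamental group $K$. Its unmarked vertices have valence at least $3$, so it has at most $3(\rank K-1)+2|\Xi/K|$ edges. The same argument applies to $T^v$.
\end{proof}

Fix a level $j$. An edge of $T^h_\Xi$ is \define{short} if its length is at most $h_{j+5}$ and \define{long} if its length is at least $h_{j-5}$. An edge of $T^v_\Xi$ is \define{short} if its length is at most $v_{j-5}$ and \define{long} if its length is at least $v_{j+5}$. We call $j$ \define{regular} if every edge of both trees is short or long, and no vertex of $\Xi$ has level $j$. Each orbit of edges excludes at most $10$ levels, so at most $61n$ levels fail to be regular.

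\subsection{Cells are small}
Let $j$ be regular. Remove the interiors of the long edges from both trees, and let $A\subset T^h_\Xi$ and $B\subset T^v_\Xi$ be components of what remains. A nonempty set
\[
W=X\cap(A\times B)
\]
is called a \define{$j$--cell}. The trees $A$ and $B$ may well be unbounded. Nevertheless:

\begin{lemma}\label{lem:cells}
A $j$--cell has $d_h$--diameter at most $h_{j+3}$ and $d_v$--diameter at most $v_{j-3}$.
\end{lemma}

\begin{proof}
A cell $W$ is closed and convex. Locally it is a finite union of possibly degenerate rectangles, so its frontier $\partial W$ is a locally finite graph of horizontal and vertical segments. Let $\Sigma\subset\partial W$ be a finite union of segments that injects into $X/K$. We first bound the vertical length of $\Sigma$.

Apart from countably many exceptions, a point $w$ on a vertical segment of $\Sigma$ lies on a nonsingular horizontal leaf that exits $W$ at $w$, and $w^v$ lies in a short edge. Orient this leaf in a direction of exit, and view it as a line in $T^h$. There are two possibilities.
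\begin{enumerate}
\item[(a)] After $w^h$ the line meets no vertex or short edge of $T^h_\Xi$.
\item[(b)] The line runs across an entire long edge starting at $w^h$.
\end{enumerate}
In case (a) the oriented leaf determines $w$, equivariantly. So the map from such points to $T^v_\Xi/K$ is at most two-to-one. Its image lies in the short edges, so these points have total length at most $6nv_{j-5}$.

In case (b), the horizontal leaves that cross a given long edge sweep out a rectangle of width at least $h_{j-5}$. By (S4) its height is at most $v_{j-4}$. There are at most $6n$ orbits of oriented edges, and $\Sigma$ injects into $X/K$, so these points have total length at most $6nv_{j-4}$.

Thus the vertical length of $\Sigma$ is at most $12nv_{j-4}$. Symmetrically, its horizontal length is at most $12nh_{j+4}$. In the metric
\[
d_*=d_h/h_{j+3}+d_v/v_{j-3}
\]
the total length of $\Sigma$ is therefore at most $24n/P<1/2$. On the other hand, by (S3) every set of $d_*$--diameter at most $1$ injects into $X/K$. So $\partial W$ contains no connected union of segments of length in $(1/2,1]$. Each component of $\partial W$ consequently has length at most $1/2$.

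We have $W\neq X$, since branch points are dense in $T^h$ while $A$ is locally finite. Let $\Omega$ be a component of $X\ssm W$. Every point outside $W$ lies on a leaf missing $W$, so $\Omega$ is unbounded. The closed sets $\overline\Omega$ and $X\ssm\Omega$ are connected and cover the plane, so their intersection $\partial\Omega$ is connected. It lies in $\partial W$, and hence has $d_*$--diameter at most $1/2$.

Since $X$ has one end, $X\ssm\Omega$ is compact. Both leaves through any point of $W$ must then meet $\partial\Omega$. So the projections of $W$ to the two trees lie in those of $\partial\Omega$, and the lemma follows.
\end{proof}

\subsection{Counting levels}

\begin{proof}[Proof of Proposition~\ref{prop:few}]
Suppose that a center lies on a regular level $j$. Then $j=\ell_m(\xi)$ for some $\xi=(x,k)\in\Xi$ and some $m\in X$ whose coordinates are vertices of the two trees. In particular,
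\begin{equation}\label{eq:neither}
\xi\text{ is neither above }(m,j+1)\text{ nor below }(m,j-1).
\end{equation}
Let $W$ be the $j$--cell containing $m$. Since $k\ne j$, Lemma~\ref{lem:cells} and \eqref{eq:neither} show that $x\notin W$. So the flat geodesic $[m,x]$ leaves $W$ at a point $p$. From there, its projection to one of the trees runs across a long edge $e$. Assign to $j$ the $K$--orbit of the oriented edge $e$.

There are at most $12n$ such orbits. We claim that each is assigned to at most three levels, which gives at most $61n+36n$ levels in all. Suppose instead that regular levels $j$ and $j'\ge j+3$ receive the same orbit. Use primes for the data of $j'$, and translate so that $e'=e$. We assume $e\subset T^h_\Xi$. The other case is symmetric, after exchanging the two directions and reversing the order of the levels.

Now $p^h=p'^h$ is the initial vertex $a$ of $e$. For $0< s\le h_{j+1}/2$, let $u_s$ be a point of $[m,x]$ lying over the point of $e$ at distance $s$ from $a$. By Lemma~\ref{lem:cells} we have $d_h(m,u_s)\le h_{j+1}$, so \eqref{eq:neither} gives
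\[
d_v(p,u_s)\le d_v(m,u_s)<v_{j+1}.
\]
Likewise we have points $u'_s\in[m',x']$ with $d_v(p',u'_s)<v_{j'+1}$ for $0< s\le h_{j'+1}/2$.

Edges of $T^v_\Xi$ that are short at level $j$ are also short at level $j'$. So $p$ lies in some $j'$--cell. There are two cases.

\smallskip
\noindent\textbf{Case 1:} $p\in W'$. Take $s=h_{j+1}/2$ and $u=\med(m',u_s,x')$. Since $e\subset[m'^h,x'^h]$, we have $u^h=u_s^h$. Thus
\[
d_h(m',u)\ge h_{j+1}/2\ge h_{j'-1},\qquad d_v(m',u)\le v_{j'-3}+v_{j+1}\le v_{j'-1}.
\]
So $\xi'$ is below $(m',j'-1)$, contrary to \eqref{eq:neither}.

\smallskip
\noindent\textbf{Case 2:} $p\notin W'$. Then an edge that is long at level $j'$ separates $p^v$ from $p'^v$, so $d_v(p,p')\ge v_{j'+5}$. Take $s=h_{j'+1}/2$. The points $p,p'$ lie on one vertical leaf, and $u_s,u'_s$ lie on another at distance $s$. The segments $[p^v,p'^v]$ and $[u_s^v,u_s'^v]$ overlap in length at least $v_{j'+5}-2v_{j'+1}\ge v_{j'+2}$. This gives a rectangle of width $h_{j'+1}/2$ and height at least $v_{j'+2}$, contrary to (S4).
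\end{proof}

\section{The subgroup dichotomy}\label{sec:dichotomy}

We now prove Theorem~\ref{th:dichotomy}. Since $\Gamma$ is torsion-free, we may assume $r\ge2$. With $\kappa$ as in Proposition~\ref{prop:hyp}, put
\[
L=100\kappa,\qquad P=\max\{g,900r\},\qquad N=2000(2L+1)r .
\]
For a suitable universal $C'$, the hypothesis on $\tau(\phi)$ lets us apply Proposition~\ref{prop:scales} with these values and form $\G$. We assume that no free factor of $F$ maps onto a finite-index subgroup of $\pi$, and show that $\theta(F)$ is free.

\subsection{Shortest carrier graphs}
A \define{carrier graph} is a finite connected graph $Y$, with an identification $\pi_1(Y)=F$ and a $\theta$--equivariant map $u\colon\wt Y\to\G$. We require $u$ to send vertices to vertices and edges to geodesics, possibly constant. Each edge of $Y$ inherits an integer length.

Fix a carrier graph of least total length. We may assume that every vertex has valence at least $3$, so $Y$ has at most $2r-2$ vertices and $3r-3$ edges. A point of $Y$ or $\wt Y$ is \emph{integral} if it corresponds to a vertex of $\G$. We will use minimality only through the following exchange move (compare \cite{AO}).

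\begin{lemma}[Exchange]\label{lem:exchange}
Let $p,q\in\wt Y$ be integral. Let $J$ be a subarc of an edge of $Y$ with integral endpoints. Suppose that the projection of $[p,q]$ to $Y$ runs across $J$ once and does not otherwise enter its interior. Then $J$ has length at most $d(u(p),u(q))$.
\end{lemma}

\begin{proof}
Add an edge joining the images of $p$ and $q$ in $Y$, mapped to a geodesic $[u(p),u(q)]$. Attach a $2$--cell along this edge and the projection of $[p,q]$. The result collapses to $Y$. It also collapses through $J$ to a new carrier graph, which cannot be shorter than $Y$.
\end{proof}

\subsection{Choosing where to cut}
For $z\in\Z/N\Z$, let $Y_z$ consist of all the vertices of $Y$ and those edges whose images avoid the levels congruent to $z$. For a connected subgraph $Q\subset\wt Y$, let $\Xi(Q)$ be the image under $u$ of the vertices in or adjacent to $Q$.

Let $Q$ be a component of the preimage of $Y_z$. The levels of $u(Q)$ are bounded, so the stabilizer of $Q$ maps into $\pi$. This stabilizer is a free factor of $F$, so its image $K$ has infinite index in $\pi$. The set $\Xi(Q)$ is $K$--invariant. Summing over the components of $Y_z$, we have
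\[
\sum\big(\rank K+|\Xi(Q)/K|\big)\le r+(2r-2)+2(3r-3)<9r .
\]
Let $E_z\subset\Z/N\Z$ be the set of levels of the centers of triples in $\Xi(Q)$, as $Q$ varies. By Proposition~\ref{prop:few}, $|E_z|\le900r$.

So fewer than $N/2$ residues lie within $L$ of any one $E_z$. Counting ordered pairs, we find $z_1,z_2$ such that $z_1$ is farther than $L$ from $E_{z_2}$, and $z_2$ is farther than $L$ from $E_{z_1}$.

Call the components of the preimage of $Y_{z_1}\cap Y_{z_2}$ in $\wt Y$ \define{pieces}, and call the remaining edges \define{crossing edges}. A piece is contained in a component for $z_1$ and in a component for $z_2$. Hence, for each piece $Q$,
\begin{equation}\label{eq:far}
\text{every center of a triple in $\Xi(Q)$ has level farther than $L$ from both $z_1$ and $z_2$.}
\end{equation}
In particular this holds for the image of each vertex of $\wt Y$.

On each crossing edge $e$ choose, equivariantly, a point $o_e$ whose level is congruent to $z_1$ or $z_2$. Suppose $e$ is incident to the piece $Q$, and $\xi\in\Xi(Q)$. By \eqref{eq:far} and Proposition~\ref{prop:hyp}(1), the level of the foot of $\xi$ on $u(e)$ differs from that of $u(o_e)$ by more than $99\kappa$. The next lemma says on which side of $u(o_e)$ the foot lies.

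\begin{lemma}\label{lem:side}
Let $e$ and $e'$ be crossing edges, oriented away from a piece $Q$. Suppose there is no $f\in\ker\theta$ stabilizing $Q$ with $e'=fe$. Then the feet on $u(e)$ of both endpoints of $u(e')$ lie before $u(o_e)$.
\end{lemma}

\begin{proof}
Follow the path that starts at the initial vertex of $e$, passes through $Q$, and then traverses $e'$. If the lemma fails, some edge $e''$ of this path has endpoints whose feet lie on opposite sides of $u(o_e)$. Either $e''\subset Q$ or $e''=e'$.

Put $p_1=o_e$. Choose an integral point $p_2\in e$ whose image lies between the two feet, at distance between $\kappa$ and $2\kappa$ from one of them. The levels of $u(p_1)$ and $u(p_2)$ differ by more than $97\kappa$. By Proposition~\ref{prop:hyp}(2), there are integral points $q_1,q_2\in e''$ with $d(u(p_i),u(q_i))\le\kappa$. By \eqref{eq:far}, the points $p_1$ and $q_1$ are farther than $99\kappa$ from the ends of their edges.

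Suppose that $e''$ is not a translate of $e$ as an oriented edge. Then the projection of $[p_1,q_1]$ runs exactly once across the initial arc of $e$ of length $\kappa+1$. This is so even if $e''$ is a translate of the reverse of $e$, because $q_1$ is far from its ends. This contradicts Lemma~\ref{lem:exchange}.

So $e''=e'=fe$, where $f$ stabilizes $Q$ and therefore $\theta(f)\in\pi$. The projection of $[p_i,q_i]$ runs exactly once across the arc of $e$ between $p_i$ and $f^{-1}q_i$. By Lemma~\ref{lem:exchange} this arc has length at most $\kappa$. Hence $\theta(f)$ moves both $u(p_1)$ and $u(p_2)$ by at most $2\kappa$. Lemma~\ref{lem:acyl} gives $\theta(f)=1$, contrary to hypothesis.
\end{proof}

\subsection{Finishing the proof}

\begin{proof}[Proof of Theorem~\ref{th:dichotomy}]
Let $\overline F$ be the quotient of $F$ by the normal subgroup generated by the elements of $\ker\theta$ that stabilize a piece. It is the free product of a free group with the images of the piece stabilizers, one for each orbit of pieces. These images have infinite index in $\pi$, so they are free, and so is $\overline F$. It remains to prove that $\overline F\to\Gamma$ is injective.

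The vertex groups of this splitting inject. So a nontrivial element of the kernel translates along an axis in the Bass--Serre tree. The edges of the axis give geodesics $[x_i,y_i]$ in $\G$, for $i\in\Z$, which are images of crossing edges. Let $o_i\in[x_i,y_i]$ be the images of the chosen points. Since our element acts trivially on $\G$, the sequence $(o_i)$ is periodic.

Consecutive edges of the axis are distinct, so Lemma~\ref{lem:side} applies to them. With \eqref{eq:foot} it shows that $(x_{i+1}\cdot y_i)_{o_i}$ and $(y_{i+1}\cdot y_i)_{o_i}$ are at least $99\kappa$. As $o_{i+1}$ lies on $[x_{i+1},y_{i+1}]$, we have
\[
(x_{i+1}\cdot o_{i+1})_{o_i}\ge(x_{i+1}\cdot y_{i+1})_{o_i}\ge98\kappa .
\]
Thus $(o_{i+1}\cdot y_i)_{o_i}\ge97\kappa$, and symmetrically $(o_{i-1}\cdot x_i)_{o_i}\ge97\kappa$. Since $(x_i\cdot y_i)_{o_i}=0$, it follows that
\[
d(o_i,o_{i+1})\ge97\kappa\qquad\text{and}\qquad(o_{i-1}\cdot o_{i+1})_{o_i}\le2\kappa .
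\]

Now $(o_0\cdot o_{i+1})_{o_i}\le3\kappa$ for all $i\ge 0$, by induction: the bound for $i-1$ gives $(o_0\cdot o_{i-1})_{o_i}\ge94\kappa$, and hyperbolicity then gives the bound for $i$. So $d(o_0,o_{i+1})\ge d(o_0,o_i)+91\kappa$. This contradicts periodicity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rank}]
Put $C=3C'$. Suppose that $\theta\colon F\to\Gamma$ is onto, where $F$ has rank $r\le2g+1$, and that $\tau(\phi)\ge Cr$. Since $2g+1\le g^3$, Theorem~\ref{th:dichotomy} applies. As $\Gamma$ is not free, a free factor $A$ of $F$ maps onto a finite-index subgroup of $\pi$. Such a subgroup has rank at least $2g$, with equality only for $\pi$ itself. Also $A\ne F$. Hence $r=2g+1$, which proves the inequality.

Moreover $A$ has rank $2g$ and $\theta(A)=\pi$. So the tuple is Nielsen equivalent to one of the form $(a_1,\dots,a_{2g},t)$, where the $a_i$ generate $\pi$ and $t$ generates $\Gamma/\pi$. Further Nielsen moves replace $t$ by any element of $t^{\pm1}\pi$. Finally, all generating $2g$--tuples of $\pi$ are Nielsen equivalent, by Zieschang \cite{Zi} for $g\neq3$ and Louder \cite{Lo} in general.
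\end{proof}

\section{Sharpness}\label{sec:sharp}

In this section we prove Theorem~\ref{th:sharp}. The idea is to carry about half of $\pi$ once around the circle, paying a bounded number of generators for each step in the curve graph, so that it comes back as the other half.

We use subsurface distances $d_Y$ \cite{MM}, and say that a curve \emph{cuts} $Y$ if its projection to $Y$ is nonempty. There is a constant $B$ with the following properties. Disjoint curves cutting $Y$ satisfy $d_Y\le B$. If $d_Y(\alpha,\beta)>B$, every geodesic from $\alpha$ to $\beta$ has a vertex that does not cut $Y$ \cite{MM}. If $\partial Y$ cuts $Y'$, $\partial Y'$ cuts $Y$, and $\alpha$ cuts both, then $d_Y(\partial Y',\alpha)\le B$ or $d_{Y'}(\partial Y,\alpha)\le B$ \cite{Be}. The distance estimate below is a standard use of these facts; compare \cite{CLM}.

\begin{proof}[Proof of Theorem~\ref{th:sharp}]
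Write $g=2a+b$ with $a\ge1$ and $b\in\{1,2\}$. Choose disjoint subsurfaces $Z_0,Z_1$ of genus $a$, each with one boundary component, and an orientation-preserving homeomorphism $\sigma$ exchanging them. Let $f$ be the identity on $Z_1$ and pseudo-Anosov on its complement. Put $\psi=f^m\sigma$, so that $\psi(Z_0)=Z_1$, and define
\[
Z_i=\psi^i(Z_0),\qquad c_i=\partial Z_i,\qquad Y_i=\overline{S\ssm Z_i}.
\]
Then $Z_{i-1}$ and $Z_{i+1}$ lie in $Y_i$. Since $c_2=f^m(c_0)$, we can choose $m$ so that $d_{Y_i}(c_{i-1},c_{i+1})\ge10B$ for all $i$.

We first compute translation distances. We claim that for $i<k$ the curve $c_k$ cuts $Y_i$, with $d_{Y_i}(c_{i+1},c_k)\le B$. This is clear for $k=i+1$. For $k>i+1$, induction on $k-i$ gives $d_{Y_{i+1}}(c_i,c_k)\ge9B$. So $c_k$ crosses $c_i$, and the third property above proves the claim. By symmetry,
\[
d_{Y_i}(c_j,c_k)\ge8B\qquad\text{whenever }j<i<k .
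\]

For each $0<i<k$, a geodesic from $c_0$ to $c_k$ therefore has a vertex contained in $Z_i$. These vertices are distinct. Indeed, a curve in $Z_i$ cuts $Y_{i+1}$, so it does not lie in $Z_{i+1}$. If it lay in $Z_{i'}$ with $i'>i+1$, we would have $d_{Y_{i+1}}(c_i,c_{i'})\le2B$. Thus $k-2\le d_S(c_0,c_k)\le k$. It follows that $\psi$ has stable translation length $1$, so it is pseudo-Anosov, and that $\tau(\psi^n)=n$.

Now let $n$ be odd and $\phi=\psi^n$. With a basepoint on $c_0$, the groups $A_0=\pi_1(Z_0)$ and $B_0=\pi_1(Y_0)$ generate $\pi$. The surface $Y_{i+1}$ is obtained from $Z_i$ by attaching $2b$ bands, and it contains $Z_{i+2}$. So we can successively choose subgroups
\[
A_0<B_1>A_2<B_3>\cdots>A_{n-1}<B_n
\]
of $\pi$, with $A_i$ representing $Z_i$ and $B_i$ representing $Y_i$, such that $B_{i+1}$ is generated by $A_i$ and $2b$ further elements. Hence some $2a+b(n+1)$ elements generate a subgroup containing both $A_0$ and $B_n$.

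Since $Y_n=\phi(Y_0)$, there is $t\in\Gamma$, generating $\Gamma/\pi$, with $t^{-1}B_nt=B_0$. Adding $t$ gives a generating set of $\Gamma$. Its size is
\[
2a+b(n+1)+1=g+bn+1\le g+2n+1 .
\]
For the last assertion, take the largest odd $n<g/2$.
\end{proof}

\end{document}
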